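\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\Ex{\mathsf E}
\newcommand\Pol{\mathsf P}
\newcommand\Qq{\mathsf Q}
\newcommand\rr{\mathfrak r}
\newcommand\eps{\varepsilon}
\newcommand\supp{\operatorname{supp}}
\numberwithin{equation}{section}
\newtheoremstyle{numthm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
 {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{numdef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
 {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\theoremstyle{numthm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{numdef}
\newtheorem{dfn}[equation]{Definition.}
\newtheorem{que}[equation]{Questions.}
\newtheorem{rmk}[equation]{Remark.}

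\begin{document}
\title{Critical polymers in random potentials on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37; 60G50, 60K05, 82D60}

\begin{abstract}
Consider a finitely supported random walk with spectral radius $\rho$ on a group which is not virtually cyclic, killed by an i.i.d.\ potential. We show that there are only two possibilities. Either the averaged survival probability is $\rho^n$ times a factor that decays faster than every power, and the surviving walk has sublinear range. Or it is asymptotic to $A\lambda^n$, and the surviving walk has a positive limiting speed. The critical point between the two phases belongs to the second one. Ioffe and Velenik had proved ballisticity at the critical point for the nearest neighbour walk on $\Z^d$. For symmetric walks, we obtain purely exponential asymptotics also in a fixed environment, throughout the second phase.
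\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a finitely generated group with identity $e$, and let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup. The random walk $(X_n)_{n\ge0}$ starts at $e$ and has transition probabilities $p(x,y)=\mu(x^{-1}y)$. Its \emph{spectral radius} is $\rho=\limsup p^{(n)}(e,e)^{1/n}$, and its \emph{range} is $R_n=\#\{X_1,\dots,X_n\}$. We assume throughout that $\Gamma$ is \emph{not virtually cyclic.}

An \emph{environment} is a family $u=(u(x))_{x\in\Gamma}$ of i.i.d.\ random variables in $[0,1]$. The walk survives each arrival at $x$ with probability $u(x)$, so that $-\log u$ is a random potential. We suppose that $u(e)$ is non-constant, and normalise its essential supremum to be $1$. Writing $\Ex$ for expectation over the walk and $\PP,\EE$ for the environment, the \emph{quenched} and \emph{annealed} survival probabilities are
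$$
Z_n^u=\Ex\Bigl[\,\prod_{t=1}^n u(X_t)\Bigr]\quad\text{and}\quad Z_n=\EE\, Z_n^u\,.
$$
The \emph{polymer measure} $\Pol_n$ is the annealed law of $(X_0,\dots,X_n)$, conditioned on survival up to time $n$. The basic example is that of \emph{Bernoulli traps,} where $u(x)=1$ with probability $e^{-\beta}$ and $u(x)=0$ otherwise. Then $Z_n=\Ex[e^{-\beta R_n}]$.

The walk can survive by staying in a large harmless region, which gives $Z_n\ge\rho^ne^{-o(n)}$. When $\rho<1$, it may be cheaper to run away.

\begin{dfn}\label{def:phases}
The model is \emph{extended} if $\sum_n Z_n\,\rho^{-n}=\infty$, and \emph{collapsed} otherwise.
\end{dfn}

The delicate case is the border between the two phases, where both strategies have the same exponential cost. The problem is to decide which of them is then used.

On $\Z^d$, the subject goes back to {\sc Donsker and Varadhan}~\cite{DV}; see the book of {\sc Sznitman}~\cite{Sz}. There, $\rho<1$ requires a drift. Small drifts were treated in \cite{Sz} and by {\sc Flury}~\cite{Fl}, and large ones by {\sc Ioffe and Velenik}~\cite{IV1}. {\sc Mehra and Grassberger}~\cite{MG} predicted that the speed jumps at the critical drift. This was confirmed by the following theorem; see also {\sc Kosygina and Mountford}~\cite{KM}.

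\begin{thm}[\cite{IV2}]\label{thm:IV}
Let $\Gamma=\Z^d$ with $d\ge2$, and let $\mu(g)$ be proportional to $\exp\langle\xi,g\rangle$ on the $2d$ unit vectors. If the drift $\xi$ is critical, then under $\Pol_n$ the endpoint satisfies a law of large numbers with non-zero velocity, and a central limit theorem.
\end{thm}

The proof uses the convex geometry of the Lyapunov norm, and cuts the path at points where past and future lie in opposite cones. A general group has no such cones. On the other hand, on a non-amenable group one always has $\rho<1$, see \cite[\S12]{Wo}, so that the problem arises even for simple random walk. Brownian motion among obstacles in hyperbolic space was studied by {\sc Sznitman}~\cite{Sz2}, but we know of no counterpart of Theorem \ref{thm:IV} beyond $\Z^d$, not even for free groups.

In this paper we solve the problem on all groups which are not virtually cyclic, for all walks and environments as above. In the extended case, we show that
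\begin{equation}\label{eq:main}
Z_n=\lambda^n\bigl(A+O(n^{-b})\bigr)\quad\text{for every }b>0,
\end{equation}
where $A>0$ and $\lambda\ge\rho$, that $\Pol_n$ converges, and that the polymer has a positive limiting speed. The collapsed case is stable under small perturbations. Hence the critical point is extended, and there \eqref{eq:main} holds with $\lambda=\rho$. For $\Gamma=\Z$ this is false (Remark \ref{rmk:Z}).

After the preliminaries of \S\ref{sec:prelim}, we prove in \S\ref{sec:loops} that the polymer rarely comes back after a long time. As in \cite{Sz} and \cite{IV2}, a long return is expensive either because it passes close to obstacles or because it needs a large region without them. In \S\ref{sec:renewal}, the cones are replaced by an exact renewal structure, obtained by expanding the self-attraction with positive weights. Expansions of this kind were used for the polaron by {\sc Mukherjee and Varadhan}~\cite{MV}, and for the Potts model by {\sc Ott and Velenik}~\cite{OV}. The main theorem is in \S\ref{sec:dichotomy}, and \S\ref{sec:traps} applies it to Bernoulli traps. In \S\ref{sec:quenched}, we show that for symmetric walks, $Z_n^u/Z_n$ converges almost surely to a limit with mean $1$ in the entire extended phase. We end with some questions in \S\ref{sec:final}.

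\section{Preliminaries; weights of paths}\label{sec:prelim}

\noindent\textbf{A. Notation}
\\[5pt]
Let $d$ be the word metric of $\supp\mu\cup(\supp\mu)^{-1}$, let $|x|=d(e,x)$, and let $B(x,s)$ be the closed ball of radius $s$ around $x$. Since $\Gamma$ is not virtually cyclic, a theorem of {\sc Wilkie and van den Dries}~\cite{WD} gives
\begin{equation}\label{eq:growth}
b_s:=\#B(e,s)\ge s^2/2\qquad(s=1,2,\dots).
\end{equation}
We fix $\theta\in(0,1/2]$ with
\begin{equation}\label{eq:theta}
\EE\,u(e)\ge\theta\quad\text{and}\quad\PP[u(e)\le1-\theta]\ge\theta.
\end{equation}
Constants $C$ depend only on $\Gamma,\mu,\theta$, and may change from line to line.

A \emph{path} of length $|\gamma|=n$ is a sequence $\gamma=(x_0,\dots,x_n)$ with $p(\gamma)=\prod_{t=1}^np(x_{t-1},x_t)>0$. It starts at $e$ unless stated otherwise. There is $k_0$ such that for all $x,y$, some path from $x$ to $y$ has length between $1$ and $k_0(d(x,y)+1)$.

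Put $U_j=\EE[u(e)^j]$ with $U_0=1$, and $q_j=U_j/U_{j-1}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:q}
\theta\le q_1\le q_2\le\dots\le1,\quad\text{and}\quad q_1<1.
\end{equation}
Let $\ell_\gamma(x)$ be the number of $t\in[1,n]$ with $x_t=x$, and let $j_t$ be the number of $s\in[1,t]$ with $x_s=x_t$. Then
\begin{equation}\label{eq:W}
W(\gamma):=\EE\prod_{t=1}^nu(x_t)=\prod_xU_{\ell_\gamma(x)}=\prod_{t=1}^nq_{j_t}\,.
\end{equation}
For a parameter $z\in[1,1/\rho]$, we use the \emph{weights}
$$
w^u(\gamma)=z^np(\gamma)\prod_{t=1}^nu(x_t)\quad\text{and}\quad w(\gamma)=\EE\,w^u(\gamma)=z^np(\gamma)W(\gamma).
$$
The paths of length $n$ have total weight $a_n=z^nZ_n$. We set $\chi(z)=\sum_na_n$ and
$$
\chi_N(z)=\sum_{n=0}^Na_n\,,\qquad\chi_N^*(z)=\sum_{n=0}^N(n+1)\,a_n\,.
$$

\medskip
\noindent\textbf{B. Two elementary bounds}

\begin{lem}\label{lem:lower}
$\liminf Z_n^{1/n}\ge\rho$.
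\end{lem}

\begin{proof}
Given $\eps\in(0,\rho)$, choose $k\ge1$ with $p^{(k)}(e,e)\ge(\rho-\eps)^k$. With probability at least $(\rho-\eps)^n$, the walk is at $e$ at all multiples of $k$ up to $n$, and so stays in $B(e,k)$. With positive probability, $u\ge1-\eps$ on this ball.
\end{proof}

Call $x$ a \emph{hole} if $u(x)\le1-\theta$, and let $D(x)$ be the distance from $x$ to the set of holes.

\begin{lem}\label{lem:conf}
There is $\kappa\in(0,1)$, depending only on $\mu$, such that the following holds for every function $u:\Gamma\to[0,1]$ and every $z\in[1,1/\rho]$. The paths of length $m$ from $x$ to $y$ have total $w^u$-weight at most $C^{d(x,y)}$. Those on which $D\le s$ at every vertex, where $s\ge0$ is an integer, have total $w^u$-weight at most
$$
C^{d(x,y)}\exp\bigl(-\theta\kappa^{L}\lfloor m/L\rfloor\bigr),\quad\text{where }L=k_0(s+1).
$$
\end{lem}

\begin{proof}
There is a positive function $h$ with $\sum_yp(x,y)h(y)\le\rho\,h(x)$ for all $x$, see \cite[\S7.A]{Wo}. Iterating this inequality along connecting paths gives $h(x)/h(y)\le C^{d(x,y)}$. The Doob transform $p^h(x,y)=p(x,y)h(y)/(\rho\,h(x))$ is substochastic, and its non-zero entries are bounded below by some $\kappa\in(0,1)$.

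Consider the killed Markov chain with transition probabilities $p^h(x,y)u(y)$. For a path from $x$ to $y$, the weight $w^u(\gamma)$ is $(z\rho)^mh(x)/h(y)$ times the probability that this chain follows $\gamma$. This gives the first bound. From a vertex with $D\le s$, a path of length between $1$ and $L$ leads to a hole. So the chain dies within $L$ steps with probability at least $\theta\kappa^L$. The Markov property at the multiples of $L$ gives the second bound.
\end{proof}

\section{Long returns}\label{sec:loops}

Let $\alpha=1/(4k_0|\log\kappa|)$ and $s_m=\lfloor\alpha\log m\rfloor$. For $s=s_m$, we have $\kappa^L\ge\kappa^{k_0}m^{-1/4}$ in Lemma \ref{lem:conf}. Hence there is $m_0\ge2$ such that the exponential factor in that lemma is at most $e^{-\sqrt m}$ for $m\ge m_0$.

\begin{dfn}\label{def:near}
A \emph{near-loop} of $\gamma=(x_0,\dots,x_n)$ is an interval $[t,t+m]\subset[0,n]$ of length $m\ge1$ with $d(x_t,x_{t+m})\le\alpha\log m$. For $k\in[0,n]$, let $m(k)$ be the largest $m$ such that a near-loop of length $m$ meets $[k-m,k+m]$, or $0$ if there is none.
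\end{dfn}

\begin{pro}\label{pro:excise}
There is a function $\eps(K)$, depending only on $\Gamma,\mu,\theta$, which is $O(K^{-b})$ for every $b$, such that the following holds for all $z\in[1,1/\rho]$ and $K\ge m_0$.
\\[4pt]
\emph{(a)} For every $N$,
$$
\sum_{|\gamma|\le N}w(\gamma)\;\#\{k:m(k)\ge K\}\le\eps(K)\,\chi^*_N(z).
$$
\emph{(b)} Let $M\ge K$, and let $k_1,\dots,k_l\in[0,n]$ have mutual distances at least $5M^4$. The paths of length $n$ with $m(k_i)\ge K$ for all $i$ and $m(k)\le M$ for all $k$ have total weight at most $\eps(K)^l\max_{n'\le n}a_{n'}$.
\end{pro}

The proof consists in cutting out a piece of the path near each of the given times. We first locate that piece.

\begin{lem}\label{lem:types}
Let $m=m(k)\ge m_0$. For each environment, there is an interval $J=[t_1,t_2]\subset[k-2m^2,k+2m^2]$ with $d(x_{t_1},x_{t_2})\le2\alpha\log m$ which is of one of the following types.
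\begin{itemize}
\item[(I)] $t_2-t_1=m$, and $D(x_t)\le s_m$ for all $t\in J$.
\item[(II)] There is a ball $B(y,s_m)$ without holes such that $t_1$ and $t_2$ are the first and the last time at which $\gamma$ is in this ball.
\end{itemize}
\end{lem}

\begin{proof}
The near-loop which defines $m(k)$ lies in $[k-2m,k+2m]$. If it is not of type (I), it contains a time $t$ such that $B(x_t,s_m)$ has no holes. Define $J\ni t$ as in (II), and let $m'=t_2-t_1$. Then $d(x_{t_1},x_{t_2})\le\alpha\log(m^2)$. If $m'\ge m^2$, then $J$ would be a near-loop of length $m'\ge2m$ which meets $[k-m',k+m']$. This contradicts the maximality of $m$. Hence $m'<m^2$, and $J$ lies in the stated interval.
\end{proof}

The \emph{label} of $J$ consists of $m$, the type, the integers $t_1-k$ and $t_2-t_1$, the element $x_{t_1}^{-1}x_{t_2}$ and, for type (II), the element $x_{t_1}^{-1}y$. Since $b_s\le C^s$, there are at most $m^C$ labels with a given $m$.

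\begin{proof}[\rm\textbf{Proof of Prop.\ \ref{pro:excise}}]
(b) Given the environment and a path as in the statement, choose an interval $J_i$ for each $k_i$, and write $m_i=m(k_i)$. These intervals have mutual distances at least $5M^4-4M^2\ge M^4$. The balls belonging to those of type (II) are disjoint. Indeed, if two of them met, their entrance points would be at distance at most $4\alpha\log M$. This would give a near-loop of length at least $M^4>M$.

We now fix the $l$ labels, which fixes the intervals. Let $\eta$ be the collection of the $l+1$ subpaths that remain when the steps within the intervals are removed. Let $w^u(\eta)$ be the product of their weights, and $w(\eta)=\EE\,w^u(\eta)$. The labels and $\eta$ determine the balls. We only need to consider those $\eta$ for which the balls are disjoint and each of them is visited only at the two ends of its own gap.

Fix such an $\eta$ and sum over the removed segments. By Lemma \ref{lem:conf}, for every $u$, an interval of type (I) contributes a factor of at most $m_i^Ce^{-\sqrt{m_i}}$. An interval of type (II) contributes at most $m_i^C$ times the indicator that its ball has no holes.

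Next, take the expectation. In each ball, $w^u(\eta)$ depends on at most one variable, namely $u(x_{t_1})$. By independence and \eqref{eq:theta}, the other sites of the ball give a factor of at most $(1-\theta)^{b_{s}-1}$, where $s=s_{m_i}$. So the paths with the given labels have total weight at most
\begin{equation}\label{eq:excise}
\prod_{i=1}^lm_i^C\Bigl(e^{-\sqrt{m_i}}+(1-\theta)^{b_{s_{m_i}}}\Bigr)\sum_\eta w(\eta).
\end{equation}

For each $g\in\Gamma$, fix a shortest path from $e$ to $g$, of length $0$ if $g=e$. Fill the gaps of $\eta$ with translates of these paths. We obtain a path $\gamma'$ whose length $n'$ is determined by $n$ and the labels, and $n'\le n$ because the inserted paths are shortest ones. Moreover, $\eta$ can be recovered from $\gamma'$.

The $i$-th gap receives at most $k_0(2\alpha\log m_i+1)$ steps. By \eqref{eq:q} and \eqref{eq:W}, each of them multiplies the weight by at least $\theta\min_{\supp\mu}\mu$. Thus $\sum_\eta w(\eta)\le a_{n'}\prod_im_i^C$. Summing \eqref{eq:excise} over the labels proves (b) with
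$$
\eps(K)=\sum_{m\ge K}m^C\Bigl(e^{-\sqrt m}+(1-\theta)^{b_{s_m}}\Bigr).
$$
By \eqref{eq:growth}, this is $O(K^{-b})$ for every $b$.

(a) Apply the same argument to a single time $k$. The bound $M$ is not needed in this case. For a fixed label, the map $(n,k)\mapsto(n',t_1)$ is injective, and $0\le t_1\le n'\le N$. So the sum of $a_{n'}$ over all pairs $(n,k)$ is at most $\chi_N^*(z)$.
\end{proof}

From now on, we fix $K\ge m_0$ with $\eps(K)\le1/16$, and call $k$ \emph{good} for $\gamma$ if $m(k)<K$. A closed subpath is a near-loop. So for good $k$,
\begin{equation}\label{eq:good}
s\le k\le t\ \text{ and }\ x_s=x_t\quad\Longrightarrow\quad t-s<K.
\end{equation}
Proposition \ref{pro:excise}(a) gives
\begin{equation}\label{eq:many}
\sum_{|\gamma|\le N}w(\gamma)\;\#\{k:k\text{ is good}\}\ge\tfrac12\,\chi_N^*(z).
\end{equation}
This leads to a differential inequality of the kind which the bubble condition provides for self-avoiding walks, compare with \cite[\S1.5]{MS}.

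\begin{cor}\label{cor:diff}
With $C_0=2\theta^{-K}$, we have for all $N$ and all $z\in[1,1/\rho]$
$$
\chi_N'(z)\le\chi_N^*(z)\le C_0\,\chi_N(z)^2.
$$
\end{cor}

\begin{proof}
The first inequality is clear. For the second, cut $\gamma$ at a good time $k$ into $\gamma_1$ and $\gamma_2$. For $t>k$, the factor $q_{j_t}$ in \eqref{eq:W} is the same for $\gamma$ and $\gamma_2$ unless $x_t\in\{x_1,\dots,x_k\}$. By \eqref{eq:good}, this happens for fewer than $K$ values of $t$. Hence $W(\gamma)\le\theta^{-K}W(\gamma_1)W(\gamma_2)$, and the left hand side of \eqref{eq:many} is at most $\theta^{-K}\chi_N(z)^2$.
\end{proof}

\section{The renewal structure}\label{sec:renewal}

\noindent\textbf{A. Marked paths}
\\[5pt]
Put $\Delta_1=q_1$ and $\Delta_i=q_i-q_{i-1}$ for $i\ge2$. These numbers are non-negative by \eqref{eq:q}. A \emph{marking} of $\gamma$ is a sequence of integers $(i_1,\dots,i_n)$ with $1\le i_t\le j_t$. We give the marked path the weight $z^np(\gamma)\prod_t\Delta_{i_t}$. By \eqref{eq:W}, these weights add up to $w(\gamma)$.

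Among the times in $[1,t]$ at which $\gamma$ is at $x_t$, let $\sigma_t$ be the $i_t$-th largest. Thus $\sigma_t=t$ when $i_t=1$. We call $k\in[0,n]$ a \emph{break} if $\sigma_t>k$ for all $t>k$. A marked path of length $n\ge1$ is \emph{irreducible} if its only breaks are $0$ and $n$.

If $k$ is a break, then $(i_{k+1},\dots,i_n)$ is a marking of $(x_k,\dots,x_n)$. Conversely, translate one marked path to the endpoint of another and concatenate the two. The result is a marked path, whose breaks are those of the two pieces, and whose weight is the product of their weights. The pieces are allowed to intersect.

Therefore every marked path is in a unique way a concatenation of irreducible ones. Let $I_nz^n$ be the total weight of the irreducible marked paths of length $n$, and let $I(z)=\sum_{n\ge1}I_nz^n$. Then
\begin{equation}\label{eq:renewal}
\chi(z)=\sum_{j=0}^\infty I(z)^j,\quad\text{and}\quad I_1=q_1>0.
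\end{equation}

\medskip
\noindent\textbf{B. The length of an irreducible piece}

\begin{thm}\label{thm:tail}
Suppose that $z\in[1,1/\rho]$ and $I(z)\le1$. Then $I_nz^n=O(n^{-b})$ for every $b$. If $z<1/\rho$, then $I_nz^n$ decays exponentially.
\end{thm}

\begin{proof}
The numbers $a_n$ are the renewal probabilities of a possibly defective renewal process, so $a_n\le1$. Given $\gamma$, choose the marks independently, with $i_t=i$ having probability $\Delta_i/q_{j_t}$. Let $\pi(\gamma)$ be the probability that the result is irreducible. Then $I_nz^n=\sum_{|\gamma|=n}w(\gamma)\pi(\gamma)$.

Call $k\in[0,n-1]$ \emph{$H$-free} if there are no $s\le k<t$ with $x_s=x_t$ and $t-s\ge H$. Such a $k$ is a break as soon as $i_t=1$ for all $t\in(k,k+H)$, and this has probability at least $\theta^H$. Consequently, if $(0,n)$ contains $l$ times which are $H$-free and have mutual distances at least $H$, then
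\begin{equation}\label{eq:pi}
\pi(\gamma)\le(1-\theta^H)^l.
\end{equation}

Let $n$ be large, $M=\lfloor n^{1/8}\rfloor$, $l=\lfloor(n-1)/(5M^4)\rfloor$ and $k_i=5M^4i$ for $1\le i\le l$. Note that $l$ is of order $\sqrt n$. We divide the paths of length $n$ into three classes.
\begin{itemize}
\item Those with $m(k)>M$ for some $k$ have total weight at most $\eps(M)(n+1)^2$, by Proposition \ref{pro:excise}(a).
\item Among the others, those for which at least $l/2$ of the $k_i$ are not good have total weight at most $2^l\eps(K)^{l/2}\le2^{-l}$, by Proposition \ref{pro:excise}(b).
\item The remaining ones have total weight at most $1$. Good times are $K$-free, so these paths satisfy $\pi(\gamma)\le(1-\theta^K)^{l/2}$.
\end{itemize}
This proves the first statement.

Now let $z\rho<1$. Choose $\delta>0$ with $\zeta=z\rho\,e^\delta<1$, and then $H$ so large that $\sum_{m\ge H}\zeta^m\le1-e^{-\delta/8}$. If more than $n/2$ times are $H$-free, then $\pi(\gamma)$ is exponentially small by \eqref{eq:pi}.

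Otherwise, at least $n/2$ times are covered by intervals $[s,t)$ with $x_s=x_t$ and $t-s\ge H$. A minimal subcover splits into two families of disjoint intervals, and one of them has total length at least $n/4$. Deleting its loops leaves a path $\gamma'$ of length $n'\le n$ with $W(\gamma)\le W(\gamma')$. We recover $\gamma$ by inserting a finite sequence of such loops at each of the $n'+1$ vertices of $\gamma'$. Since $p^{(m)}(e,e)\le\rho^m$, these paths $\gamma$ have total weight at most
$$
e^{-\delta n/4}\sum_{n'\le n}a_{n'}\Bigl(1-\sum_{m\ge H}\zeta^m\Bigr)^{-(n'+1)}\le(n+1)\,e^{\delta/8}\,e^{-\delta n/8}.\qedhere
$$
\end{proof}

\section{The two phases}\label{sec:dichotomy}

Here is the main result. All statements involving $b$ hold for every $b>0$.

\begin{thm}\label{thm:main}
Let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup, where $\Gamma$ is not virtually cyclic. Let $u$ be an i.i.d.\ environment as in \S\ref{sec:intro}.
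\\[4pt]
\emph{(a)} In the extended case, there are $\lambda\ge\rho$ and $A>0$ with $Z_n=\lambda^n\bigl(A+O(n^{-b})\bigr)$. There is a probability measure $\Qq$ on infinite paths such that the laws of $(X_0,\dots,X_{n-k})$ under $\Pol_n$ and $\Qq$ are at total variation distance $O(k^{-b})$, uniformly in $n\ge k$. There are constants $v>0$ and $\rr>0$ such that
$$
|X_n|/n\to v\quad\text{and}\quad R_n/n\to\rr,
$$
both $\Qq$-almost surely and in $\Pol_n$-probability. For every homomorphism $f:\Gamma\to\R^d$, there is $v_f\in\R^d$ such that the $\Pol_n$-law of $(f(X_n)-nv_f)/\sqrt n$ converges to a centred, possibly degenerate Gaussian law.
\\[4pt]
\emph{(b)} In the collapsed case, $Z_n^{1/n}\to\rho$ and $Z_n=O(\rho^nn^{-b})$. For each $\eps>0$, the probability $\Pol_n[R_n\ge\eps n]$ decays exponentially. In particular, the speed is zero.
\end{thm}

For (b), and also in the next section, we need that the collapsed phase is open.

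\begin{lem}\label{lem:open}
Let $(u_t)_{0\le t\le t_0}$ be environments which satisfy \eqref{eq:theta} with a common $\theta$. Suppose that their moments are continuously differentiable in $t$, with $0\le U_j'(t)\le c\,j\,U_j(t)$ for some constant $c$. If $u_0$ is collapsed, then so is $u_t$ for small $t$.
\end{lem}

\begin{proof}
Take $z=1/\rho$. By \eqref{eq:W}, $\partial_tW(\gamma)\le c\,|\gamma|\,W(\gamma)$. Corollary \ref{cor:diff} gives $\partial_t\chi_N\le c\,C_0\,\chi_N^2$. So $1/\chi_N$ decreases by at most $c\,C_0\,t$ between $0$ and $t$, uniformly in $N$.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Thm.\ \ref{thm:main}}]
(a) Let $z$ be the radius of convergence of $\chi$, and $\lambda=1/z$. By $Z_n\le1$ and Lemma \ref{lem:lower}, $z\in[1,1/\rho]$.

We claim that $\chi(z)=\infty$. If $z=1/\rho$, this is the hypothesis. If $z<1/\rho$, Corollary \ref{cor:diff} yields $1/\chi_N(z+\delta)\ge1/\chi(z)-C_0\delta$ for small $\delta$ and all $N$. So $\chi(z)<\infty$ would imply $\chi(z+\delta)<\infty$ for some $\delta>0$, which is impossible.

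By \eqref{eq:renewal} and monotone convergence, $I(z)=1$. Thus the weights of the irreducible marked paths form a probability distribution. The length $\tau$ of such a path equals $1$ with positive probability, and it has all moments by Theorem \ref{thm:tail}. Under these two conditions, the renewal theorem holds with an error smaller than every power, see {\sc Pitman}~\cite{Pi}:
\begin{equation}\label{eq:an}
a_n=A+O(n^{-b}),\quad\text{where $1/A$ is the mean of $\tau$.}
\end{equation}

Let $\Qq$ be the law of the concatenation of an i.i.d.\ sequence of irreducible pieces, and let $0=T_0<T_1<\dots$ be its junction times. Then $\Pol_n$ is the $\Qq$-law of the first $n$ steps, conditioned on $n$ being a junction time.

Let $T$ be the first junction time which is at least $n-k$. On the $\sigma$-algebra of the pieces up to time $T$, the conditioned measure has density $a_{n-T}/a_n$ with respect to $\Qq$, where $a_j=0$ for $j<0$. This density is $1+O(k^{-b})$ when $T\le n-k/2$. Decomposing according to the last junction time before $n-k$, we get
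$$
\Qq[T>n-k/2]\le\sum_{i\ge\lfloor k/2\rfloor}\Qq[\tau>i]=O(k^{-b}).
$$
This proves the total variation bound.

Under $\Qq$, the sequences $|X_{T_j}|$ and $R_{T_j}$ are subadditive functionals of the i.i.d.\ pieces, and both are bounded by $T_j$. By the subadditive ergodic theorem \cite{Ki}, they converge almost surely to constants when divided by $j$. As $T_j/j\to1/A$, the almost sure limits $v$ and $\rr$ exist. The pairs $(T_j,f(X_{T_j}))$ are sums of i.i.d.\ vectors with all moments. So the central limit theorem for cumulative processes applies to $f(X_n)$ under $\Qq$. All these statements pass to $\Pol_n$ by the total variation bound with $k=\lfloor n^{1/4}\rfloor$.

It remains to show that $\rr$ and $v$ are positive. By \eqref{eq:good}, a path occupies any given site at no more than $K$ good times. Hence \eqref{eq:many} implies
$$
\sum_{n\le N}a_n\int(R_n+1)\,d\Pol_n\ge\frac1{2K}\sum_{n\le N}(n+1)\,a_n\,.
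$$
Letting $N\to\infty$ and using \eqref{eq:an}, we obtain $\rr\ge1/(2K)$.

Next, $W(\gamma)\le q_1^{R_n}$ by \eqref{eq:W}, and $z^np^{(n)}(e,x)\le C^{|x|}$ by Lemma \ref{lem:conf} with $u\equiv1$. Summing over $|x|\le\eps n$ gives
$$
a_n\,\Pol_n\bigl[R_n\ge\rr n/2,\ |X_n|\le\eps n\bigr]\le q_1^{\rr n/2}\,C^{\eps n}.
$$
For small $\eps>0$, this tends to $0$. Therefore $v\ge\eps$.

(b) Take $z=1/\rho$. By \eqref{eq:renewal}, $I(z)<1$. By Theorem \ref{thm:tail}, all derivatives of $I$ are finite at $z$, and hence so are those of $\chi=1/(1-I)$. Thus $\sum_nn^bZ_n\rho^{-n}<\infty$. Lemma \ref{lem:lower} now gives $Z_n^{1/n}\to\rho$.

Consider $u_t=u+t(1-u)$ for $0\le t\le1/2$. These environments satisfy \eqref{eq:theta} with $\theta/2$, and $0\le U_j'\le j\,U_{j-1}\le j\,U_j/\theta$. By Lemma \ref{lem:open}, we can fix $t>0$ such that $u_t$ is collapsed. We have $U_j(t)>U_j(0)$ for every $j\ge1$.

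A path with $R_n\ge\eps n$ has at least $\eps n/2$ sites with $1\le\ell_\gamma(x)\le2/\eps$. By \eqref{eq:W}, its weight for $u$ is at most $e^{-cn}$ times its weight for $u_t$, with some $c>0$. Therefore $Z_n\Pol_n[R_n\ge\eps n]=O(e^{-cn}\rho^n)$, and Lemma \ref{lem:lower} gives the exponential decay. Finally, $|X_n|\le R_n$.
\end{proof}

\section{Bernoulli traps}\label{sec:traps}

We return to $Z_n(\beta)=\Ex[e^{-\beta R_n}]$, and write $\lambda(\beta)=\lim Z_n(\beta)^{1/n}$. The next theorem applies in particular to every walk as above on every non-amenable group.

\begin{thm}\label{thm:traps}
Suppose that $\rho<1$. There is $\beta_c\in(0,\infty)$ such that the model is extended if and only if $\beta\le\beta_c$. At the critical point,
$$
\Ex[e^{-\beta_cR_n}]=\rho^n\bigl(A+O(n^{-b})\bigr)\quad\text{with }A>0,
$$
and the polymer has a positive limiting speed. On $(0,\beta_c)$, the function $\lambda$ is real analytic and larger than $\rho$, and $(\log\lambda)'=-\rr$.
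\end{thm}

\begin{proof}
Since $Z_n\ge e^{-\beta n}$, the model is extended for $\beta\le-\log\rho$.

A path with $R_n=j\ge1$ lies in a connected set $F\ni e$ with at most $j+1$ elements, and there are at most $C^j$ such sets. Apply Lemma \ref{lem:conf} with $z=1/\rho$, $\theta=1/2$ and $u=\mathbf 1_F$, so that $D\le j+1$ on $F$. Summing over the endpoint and the length, we see that the paths in $F$ satisfy $\sum_\gamma\rho^{-|\gamma|}p(\gamma)\le C^j$. Here $C$ does not depend on $\beta$. Hence $\chi(1/\rho)\le1+\sum_je^{-\beta j}C^j$, which is finite for large $\beta$.

As $Z_n$ is decreasing in $\beta$, the collapsed parameters form a half-line. It is open by Lemma \ref{lem:open}, since $U_j=e^{-\beta}$ for $j\ge1$. So it is $(\beta_c,\infty)$, and Theorem \ref{thm:main}(a) applies at $\beta_c$. From $Z_n(\beta_c)\le e^{\delta n}Z_n(\beta_c+\delta)$ for all $\delta>0$, we get $\lambda(\beta_c)=\rho$.

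For $\beta\le\beta_c$ and all $\beta'>0$, Jensen's inequality under $\Pol_n$ gives
\begin{equation}\label{eq:jensen}
\log\lambda(\beta')\ge\log\lambda(\beta)+(\beta-\beta')\,\rr(\beta).
\end{equation}
Taking $\beta=\beta_c$ shows that $\lambda>\rho$ on $(0,\beta_c)$.

Finally, $I_n$ is a homogeneous polynomial of degree $n$ in $\Delta_1=e^{-\beta}$ and $\Delta_2=1-e^{-\beta}$, with non-negative coefficients. Given $\beta<\beta_c$ and $\delta>0$, we thus have $|I_n(\beta')|\le(1+\delta)^nI_n(\beta)$ for complex $\beta'$ near $\beta$. By the exponential bound of Theorem \ref{thm:tail}, $I$ is holomorphic in both variables near $(1/\lambda(\beta),\beta)$, and $\partial_zI>0$ at that point. The implicit function theorem for the equation $I=1$ shows that $\lambda$ is analytic. Its derivative is then read off from \eqref{eq:jensen}.
\end{proof}

\begin{rmk}\label{rmk:Z}
The assumption on $\Gamma$ cannot be dropped; compare with the discussion in \cite[\S1.1]{IV2}. On $\Z$, let $\mu(\pm1)$ be proportional to $e^{\pm\xi}$ with $\xi>0$. Then $\rho^{-n}Z_n$ is the expectation of $e^{\xi X_n-\beta R_n}$ for simple random walk. For $\beta<\xi$, it grows exponentially, because moving at speed $\eps$ costs only $e^{-O(\eps^2)n}$. For $\beta=\xi$, the integrand is at most $1$. So the paths with $|X_n|\ge\eps n$ contribute an exponentially small amount, and by Lemma \ref{lem:lower} the critical speed is zero.
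\end{rmk}

\section{Symmetric walks in a fixed environment}\label{sec:quenched}

Write $(\vartheta_gu)(x)=u(gx)$ for the shifted environment. For symmetric walks, the annealed asymptotics determine the quenched ones. No smallness of the disorder is needed beyond being in the extended phase, and the critical point is included.

\begin{thm}\label{thm:quenched}
Suppose that $\mu$ is symmetric and that the model is extended. Then $\lambda^{-n}Z_n^u$ converges almost surely and in $L^2(\PP)$ to a limit $\psi(u)$ with $\EE\,\psi=A$. If $u(e)>0$ almost surely, then $\psi>0$ almost surely.

For almost every $u$ with $\psi(u)>0$, the walk conditioned to survive up to time $n$ in $u$ converges in law to the Markov chain with transition probabilities
$$
\frac{p(x,y)\,u(y)\,\psi(\vartheta_yu)}{\lambda\,\psi(\vartheta_xu)}\,.
$$
This chain satisfies $|X_n|/n\to v$ and $R_n/n\to\rr$ almost surely.
\end{thm}

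\begin{proof}
On $L^2(\PP)$, let $PF(u)=\sum_g\mu(g)F(\vartheta_gu)$. This is a self-adjoint contraction, since $\mu$ is symmetric. Let $\varphi(u)=\sqrt{u(e)}$, let $\Phi$ be multiplication by $\varphi$, and let $S=\lambda^{-1}\Phi P\Phi$. The Markov property gives
$$
\lambda^{-n}Z_{n+1}^u=(P\Phi S^n\varphi)(u),\quad\text{whence}\quad\langle\varphi,S^n\varphi\rangle=\lambda\,a_{n+1}\,.
$$
By \eqref{eq:an}, the moments of the spectral measure of $S$ at $\varphi$ converge to $\lambda A$. So this measure lives on $[-1,1]$, with mass $\lambda A$ at $1$ and no mass at $-1$. If $\varphi_\infty$ is the projection of $\varphi$ onto the fixed vectors of $S$, then
$$
\|S^n\varphi-\varphi_\infty\|_2^2=\lambda\,(a_{2n+1}-A)=O(n^{-b}).
$$
These errors are summable. Therefore $\lambda^{-n}Z_n^u$ converges to $\psi=\lambda^{-1}P\Phi\varphi_\infty$, in $L^2$ and almost surely, and $\EE\,\psi=A$.

The limit satisfies $\lambda\psi(u)=\sum_g\mu(g)u(g)\psi(\vartheta_gu)$. If $u>0$, this shows that the event $\{\psi=0\}$ is shift-invariant up to null sets. By ergodicity, it has probability $0$.

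Given $u$ and survival up to time $n$, an initial path $\gamma=(x_0,\dots,x_k)$ has probability
$$
p(\gamma)\prod_{t=1}^ku(x_t)\cdot Z_{n-k}^{\vartheta_{x_k}u}\big/Z_n^u\,.
$$
When $\psi(u)>0$, this converges to the probability $\Qq^u(\gamma)$ of $\gamma$ for the stated chain. If we multiply it by $Z_n^u/Z_n$ and take the expectation, we get the probability of $\gamma$ under $\Pol_n$. By $L^2$-convergence, it follows that $\Qq=A^{-1}\,\EE[\psi(u)\,\Qq^u]$. So the $\Qq$-almost sure statements of Theorem \ref{thm:main} hold under $\Qq^u$ for almost every $u$ with $\psi(u)>0$.
\end{proof}

\section{Final remarks}\label{sec:final}

The growth of $\Gamma$ entered only through the bound on $\eps(K)$. There it ensures that a ball without holes is more expensive than a path across it. No further geometry of the group was used.

On $\Z^d$, our results cover all finite range walks, but they do not contain everything in \cite{IV2}. That paper also allows subadditive interactions which do not come from a potential, and it proves non-degeneracy of the covariance and strict convexity of the set of subcritical drifts.

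\begin{que}
(a) For which non-symmetric walks on non-amenable groups does Theorem \ref{thm:quenched} remain valid?
\\[5pt]
(b) On which groups does the distance $|X_n|$ satisfy a central limit theorem under $\Pol_n$ in the extended phase?
\end{que}

For (b), the construction of $\Qq$ suggests a starting point: at its junction times, the polymer is an ordinary random walk on $\Gamma$ whose steps have all moments.

\end{document}
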